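\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sP}{\mathsf{P}}
\DeclareMathOperator{\Hom}{Hom}

\title[Quartic threefolds with infinitely many rational points]
{A positive proportion of quartic threefolds over $\Q$ have infinitely many rational points}
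\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Does a smooth quartic threefold over $\Q$ with one rational point have infinitely many? This is expected, but it has been known only for special quartics. We prove that a positive proportion of quartic threefolds over $\Q$, ordered by height, contain a rational curve parametrized over $\Q$, and so have infinitely many rational points. The curve is built from a line meeting the threefold to order three at a point. Our main result is that 100\% of quartic threefolds satisfy the local-global principle for the existence of such a line.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^4$ be the threefold defined by a quartic form $f$ over a field $k$. An \emph{inflectional tangent} of $X$ over $k$ is a point $P\in X(k)$ together with a $k$-line through $P$ on which $f$ vanishes to order at least three at $P$. For general $P$ these lines are parametrized by a smooth conic. If the conic has a $k$-point, the fourth points of intersection of the lines with $X$ trace out a $k$-rational curve. This construction is classical, and it underlies Segre's examples of unirational quartics (\cite{Seg60}, \cite{IM71}).

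Over $\Q$, a conjecture of Colliot-Th\'el\`ene \cite{CT03} predicts that a smooth quartic threefold with points everywhere locally has a Zariski dense set of rational points. Harris and Tschinkel \cite{HT00} proved density after a finite extension of the ground field, and Massarenti \cite{Mas22} treated certain singular quartics. Over a local field, a smooth quartic threefold of characteristic zero contains a rational curve through each of its rational points, by a theorem of Koll\'ar \cite{Kol99}. No such theorem is known over $\Q$.

For random quartic threefolds, Browning, Le Boudec and Sawin \cite{BLS23} proved that the Hasse principle holds with probability one; see \cite{MS23, BZ26} for further developments. That method counts points of height bounded in terms of the equation, so it produces finitely many points on each threefold. As far as we know, the quartic threefolds previously known to have infinitely many rational points form a set of density zero. We prove the following.

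\begin{theorem}[See Section \ref{S:final}]\label{T:main}
Order the quartic threefolds over $\Q$ by height (defined in Section \ref{S:prop}).
\begin{enumerate}[(i)]
\item A positive proportion of them are smooth and contain a curve of degree at most $8$ that is birational to $\PP^1$ over $\Q$. In particular, these have infinitely many rational points.
\item This holds for 100\% of those having an inflectional tangent over $\R$ and over every $\Q_p$, and for more than 84\% of those having one over $\R$.
\end{enumerate}
\end{theorem}

Theorem \ref{T:main} follows from a local-global principle. For a place $\nu$ of $\Q$, let $\mu_\nu$ be the probability that a quartic threefold has an inflectional tangent over $\Q_\nu$, when its coefficients are chosen independently and uniformly from $[-1,1]$ or from $\Z_p$.

\begin{theorem}[See Theorem \ref{T:S} and Section \ref{S:final}]\label{T:LG}
When ordered by height, 100\% of the quartic threefolds over $\Q$ having an inflectional tangent over every $\Q_\nu$ have one over $\Q$. The proportion of all quartic threefolds having an inflectional tangent over $\Q$ exists and equals $\prod_\nu\mu_\nu>0$.
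\end{theorem}

We must find a rational point of $X$ whose conic is soluble. A random conic over $\Q$ is soluble with probability zero (\cite{Ser90}, \cite{Hoo07}), so finitely many local conditions on the point cannot achieve this. Random conic bundles over $\PP^1$ were treated by Skorobogatov--Sofos \cite{SS23} and Frei--Sofos \cite{FS26}. In our problem the base of the conic bundle is $X$ itself, and the same coefficients determine both the base and the conics.

We use a second moment, as in \cite{BLS23}. Following Zanoli \cite{Zan26} and Browning--Zanoli \cite{BZ26}, we keep only those points $x$ that are cut out by short linear forms. The new step is to show that the solubility of the conics at two points $x,x'$ is nearly independent. Adding to $f$ a form that vanishes at $x$ and has a triple point at $x'$ moves the first conic and fixes the second. We show that the only characters left almost invariant by these translations, for many $x'$, are close to characters of small order (Lemma \ref{L:inverse}). This allows us to replace solubility by its average over short progressions, which we bound from below by counting conics with a marked point.

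Section \ref{S:geom} treats the geometry and the local densities. In Section \ref{S:prop} we state three estimates and deduce from them a quantitative form of Theorem \ref{T:LG}. Section \ref{S:prel} collects facts on lattices and sieves, and Sections \ref{S:lower}--\ref{S:second} prove the three estimates. The two theorems above are proved in Section \ref{S:final}.

\begin{remark}
We do not prove Zariski density. The method also gives nothing for a quartic that has points everywhere locally but has no inflectional tangent at some place, as happens when the real locus is an oval of positive curvature.
\end{remark}

\begin{notation}
We write $V(R)$ for the module of quartic forms in $X_0,\dots,X_4$ over a ring $R$; it has rank $70$. The threefold defined by $f$ is $X_f$. Real forms carry an $O(5)$-invariant Euclidean norm $|\cdot|$. We write $\|t\|$ for the distance from $t$ to $\Z$, and $\E$ for an average over a finite set.
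\end{notation}

\section{Inflectional tangents and rational curves}\label{S:geom}

Suppose $f(x)=0$ with $x\neq0$. Choose coordinates $\ell_0,\dots,\ell_4$ in which $x=(1,0,0,0,0)$, and write
\begin{equation}\label{E:jet}
f=\ell_0^3L+\ell_0^2Q+\ell_0f_3+f_4,
\end{equation}
where $L,Q,f_3,f_4$ are forms in $\ell_1,\dots,\ell_4$ of degrees $1,2,3,4$. The inflectional tangents at $x$ are parametrized by
\[
\CC_x(f)=\{L=Q=0\}\subset\PP^3 .
\]
We call them \emph{simple} if $L\ne0$ and $\CC_x(f)$ is a smooth conic.

Let $D_x(f)$ be the determinant of the Hessian matrix of $Q$ bordered by the coefficients of $L$. It has degree $2$ in $L$ and degree $3$ in $Q$. Away from characteristic $2$, it is nonzero exactly when $\CC_x(f)$ is a smooth conic. When $x$ is a primitive vector over $\Z$ or $\Z_p$, we always use unimodular coordinates. Then $D_x(f)$ does not depend on their choice, since changing $\ell_0$ adds a multiple of $L$ to $Q$.

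\begin{lemma}\label{L:geom}
There is a nonzero polynomial $\Theta$ on $V$, defined over $\Q$, with the following properties. Let $k$ be a field of characteristic zero, and let $f\in V(k)$ satisfy $\Theta(f)\neq0$. Then $X_f$ is smooth, and:
\begin{enumerate}[(i)]
\item if $X_f$ has a simple inflectional tangent over $k$, it contains a curve of degree at most $8$ birational to $\PP^1$ over $k$;
\item if $k=\Q_\nu$ and $X_f$ has an inflectional tangent over $k$, it has a simple one.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The pairs $(f,P)$ with $P\in X_f$ form a variety of dimension $73$. Vanishing on a smooth conic imposes $7$ independent linear conditions on $f_3$. So for $f$ outside a proper closed subset of $V$, there is no point at which the conic is smooth and $f_3$ vanishes on it.

Parametrize $\CC_x(f)$ over $k$ by a vector $v$ of binary quadratic forms. The point $f_4(v)x-f_3(v)v$ lies on $X_f$ and is given by binary forms of degree $8$. Since $f_3(v)\not\equiv0$, projection from $x$ recovers $v$. Hence this map from $\PP^1$ is birational onto its image.

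(ii) The triples consisting of $f$, a point and an inflectional line form a vector bundle of rank $67$ over a flag variety of dimension $7$. The triples that are not simple form a proper closed subset. Hence, over a dense open subset of $V$, the fibres are smooth of pure dimension $4$, and their non-simple parts have dimension at most $3$. The implicit function theorem gives (ii).
\end{proof}

Over $\F_p$ there are $p^5-p^2$ smooth plane conics, and each has $p+1$ points. So a random ternary quadratic form defines a smooth conic with probability $\alpha_p$, and a random one vanishing at a given point does so with probability $\alpha_p'$, where
\begin{equation}\label{E:alpha}
\alpha_p=(1-p^{-1})(1-p^{-3}),\qquad \alpha'_p=(1-p^{-1})(1-p^{-2}).
\end{equation}
A random pair $(L,Q)$ therefore fails to define a smooth conic with probability
\[
\varrho_p=1-(1-p^{-4})\alpha_p=p^{-1}+O(p^{-2}).
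\]

Let $\mathcal S_\infty\subset[-1,1]^{70}$ and $\mathcal S_p\subset V(\Z_p)$ be the sets of forms with a simple inflectional tangent over $\R$ and $\Q_p$ respectively. By Lemma \ref{L:geom}, $\mathcal S_\nu$ has probability $\mu_\nu$. It is open by the implicit function theorem. It is semialgebraic by the theorems of Tarski and Macintyre \cite{Mac76}, so its boundary has measure zero.

\begin{proposition}\label{P:local}
We have $\mu_\infty>0$ and $\prod_p\mu_p>0.84$.
\end{proposition}

\begin{proof}
The set $\mathcal S_\infty$ is open and nonempty. For random $f\in V(\F_p)$, let $Z$ be the number of $\F_p$-points of $X_f$ with a smooth conic. By Hensel's lemma and Cauchy--Schwarz,
\[
\mu_p\geq\mathrm{Prob}(Z>0)\geq(\E Z)^2/\E Z^2 .
\]
Each of the $n=(p^5-1)/(p-1)$ points of $\PP^4(\F_p)$ is counted with probability $\pi=(1-\varrho_p)/p$.

Take two distinct points to be the first two coordinate points. The two events have only one coefficient in common, the coefficient $c$ of $X_0^2X_1^2$. Given $c=0$, each conic is smooth with probability
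\[
(1-p^{-1})\alpha_p+p^{-1}(1-p^{-3})\alpha_p'=(1-\varrho_p)\Bigl(1-\frac{p-1}{p^4-1}\Bigr).
\]
By scaling, all nonzero values of $c$ give one and the same probability. Hence both points are counted with probability $\pi^2\bigl(1+(p-1)/(p^4-1)^2\bigr)$, and
\[
\mu_p^{-1}\leq1+\frac{p-1}{(p^4-1)^2}+\frac{1-\pi}{n\pi}.
\]
This gives $\mu_2>0.885$, $\mu_3>0.969$, $\mu_5>0.993$, and $\mu_p>1-2p^{-3}$ for $p\geq7$. Since $\sum_{p\geq7}2p^{-3}<0.011$, the result follows.
\end{proof}

\section{Proportion of quartic threefolds with a rational inflectional tangent}\label{S:prop}

\subsection{Setting and a quantitative form of Theorem \ref{T:LG}}
The \emph{height} of $f\in V(\Z)$ is the largest absolute value of its coefficients. Proportions are taken among forms of height at most $H$, as $H\to\infty$. By M\"obius inversion, Theorems \ref{T:main} and \ref{T:LG} are unchanged if only primitive forms are counted.

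Fix $w$ larger than a suitable absolute constant, and let $S$ consist of $\infty$ and the primes $p\le w$. Put
\[
\Omega=V(\R)\times\prod_{p\leq w}V(\Z_p),\qquad \tilde f=(f/H,f,\dots,f)\in\Omega\quad(f\in V(\Z)).
\]
We give $\Omega$ the product of Lebesgue measure on the coefficients and the Haar probability measures.

\begin{theorem}\label{T:S}
There is an absolute constant $C$ such that the forms $f$ with $\tilde f\in\prod_{\nu\in S}\mathcal S_\nu$ and with no simple inflectional tangent over $\Q$ have upper density at most $Cw^{-1}\prod_{\nu\in S}\mu_\nu$.
\end{theorem}

We use the parameters
\[
\LL=\log H,\quad A=H\LL^3,\quad M=A^{1/4},\quad r=H^{9/10},\quad z=H^\kappa,
\]
where $\kappa>0$ is the absolute constant of Lemma \ref{L:sieve}. We also use a large integer $y>w$, which stays fixed while $H\to\infty$.

Constants implied by $\ll$ may depend on $w$ and on the fixed data $\chi,\psi,R$ below. They do not depend on $y$ unless this is indicated, but $H$ is always taken large in terms of $y$. We write $a\lesssim b$ for $a\ll\LL^{O(1)}b$. When this symbol occurs in a hypothesis, the exponents in the conclusion may depend on those in the hypothesis.

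\begin{definition}
For primitive $x\in\Z^5$, let $x^\perp$ be the lattice of integral linear forms vanishing at $x$. Let $\XX$ be the set of primitive $x$ with $A<|x|<2A$ such that $x^\perp$ has a basis $\ell_1,\dots,\ell_4$ with $|\ell_i|\leq\LL M$. Put
\[
\Lambda_x=\{f\in V(\Z): f(x)=0\},\qquad
\Lambda_x^{(3)}=\{f\in V(\Z): f\text{ vanishes to order}\geq3\text{ at }x\}.
\]
For $f\in\Lambda_x$, put $\rho_x(f)=\LL$ if $D_x(f)$ has no prime factor in $(w,z]$, and $\rho_x(f)=0$ otherwise. Put $W_x(f)=\rho_x(f)$ if $\CC_x(f)$ has a rational point, and $W_x(f)=0$ otherwise.
\end{definition}

For $q\geq1$ and a function $F$ on $\Lambda_x$, set
\[
\sT_qF(f)=\E_{h\in\Lambda_x,\ |h|\leq r}\,F(f+qh),\qquad W_x^\sharp=\sT_{y!}W_x .
\]
Both $W_x$ and $W_x^\sharp$ are invariant under translation by $\Lambda_x^{(3)}$. For a family $F=(F_x)$ of functions on the lattices $\Lambda_x$, define
\[
N[F](f)=HA^4\,\E_{x\in\XX}\,\one_{\Lambda_x}(f)F_x(f).
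\]
If $N[W](f)>0$, then $X_f$ has a simple inflectional tangent over $\Q$.

\subsection{Three estimates}
Let $\Xi$ be the product of the shell $\{1<|x|<2\}\subset\R^5$ and the sets of primitive vectors of $\Z_p^5$ for $p\leq w$, with its natural probability measure. For $x\in\XX$ put $\tilde x=(x/A,x,\dots,x)\in\Xi$.

A continuous compactly supported function $\chi\colon\Xi\times\Omega\to[0,1]$ is \emph{admissible} if, at each point $(x,f)$ of its support with $f(x)=0$, the conic $\CC_x(f)$ is smooth and soluble at every place of $S$. For such $\chi$ put
\[
\sigma(f)=\int_\Xi\chi(x,f)\,\delta(f(x))\,dx,\qquad
G_x(f)=\chi(\tilde x,\tilde f)\prod_{w<p\leq y}\frac{\one_{p\nmid D_x(f)}}{1-\varrho_p}.
\]
Here $\delta$ denotes the Leray measure on the zero set of a submersion. The function $\sigma$ is continuous on $\Omega$.

\begin{proposition}\label{P:A}
For admissible $\chi$ there is $c>0$ such that, for all large $y$, and all $H$ large in terms of $y$, we have $W_x^\sharp(f)\geq c\,G_x(f)$ for all $x\in\XX$ and $f\in\Lambda_x$.
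\end{proposition}

\begin{proposition}\label{P:B}
For fixed $R\geq1$,
\[
\limsup_{H\to\infty}H^{-70}\sum_{|f|\leq RH}\bigl(N[W](f)-N[W^\sharp](f)\bigr)^2\ll y^{-1/300}.
\]
\end{proposition}

\begin{proposition}\label{P:C}
There is an absolute constant $C_0$ such that, for admissible $\chi$ and continuous compactly supported $\psi\geq0$ on $\Omega$,
\[
\limsup_{H\to\infty}H^{-70}\sum_{f}\psi(\tilde f)\bigl(N[G](f)-\sigma(\tilde f)\bigr)^2\leq\frac{C_0}{w}\int_\Omega\psi\sigma^2 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:S}]
Let $\psi_0\colon\Omega\to[0,1]$ be continuous, with compact support $K$ in the interior of $\prod_{\nu\in S}\mathcal S_\nu$. Each $f_0\in K$ has a zero $x_0\in\Xi$ whose conic is smooth and soluble at all places of $S$. A small bump function at $(x_0,f_0)$ is admissible and gives $\sigma>0$ near $f_0$. By compactness, we can choose an admissible $\chi$ with $\sigma\geq\sigma_0>0$ on $K$.

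Suppose that $\tilde f\in K$ and that $X_f$ has no simple inflectional tangent over $\Q$. Then $N[W](f)=0$. By Proposition \ref{P:A}, either
\[
N[G](f)<\sigma(\tilde f)/2\qquad\text{or}\qquad |N[W](f)-N[W^\sharp](f)|\geq c\sigma_0/2 .
\]
Apply Proposition \ref{P:C} with $\psi=\psi_0/\sigma^2$ in the first case, and Proposition \ref{P:B} in the second. Summing over these $f$, we get
\[
\limsup_{H\to\infty} H^{-70}\sum_f\psi_0(\tilde f)\leq\frac{4C_0}{w}\int_\Omega\psi_0+O(y^{-1/300}).
\]
Let $y\to\infty$, and then let $\psi_0$ increase to $1$ on the interior of $\prod_{\nu\in S}\mathcal S_\nu$. The boundary of this set has measure zero, so the theorem follows with $C=4C_0$.
\end{proof}

\section{Preliminaries on lattices and sieves}\label{S:prel}

\subsection{Standard tools}
We use the following facts from the geometry of numbers \cite{Cas59}, together with Minkowski's second theorem. A lattice $\Lambda$ in a normed space has a \emph{reduced basis} $(g_i)$: the norms $|g_i|$ are comparable to the successive minima, and $|\sum t_ig_i|\asymp\sum|t_i||g_i|$. The dual basis then has norms $\asymp|g_i|^{-1}$. Let $\lambda(\Lambda)$ denote the largest successive minimum. In the Euclidean case, a ball of radius $t\geq\lambda(\Lambda)$ in $\Lambda\otimes\R$ contains
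\[
\bigl(1+O(\lambda(\Lambda)/t)\bigr)\,\mathrm{vol}/\det\Lambda
\]
points of any translate of $\Lambda$. If a linear functional $\phi$ maps $\Lambda$ onto $n\Z$ with $n\ge1$, then
\begin{equation}\label{E:ker}
\det(\Lambda\cap\ker\phi)=|\phi|\det\Lambda/n .
\end{equation}

\begin{lemma}\label{L:sieve}
There is an absolute $\kappa>0$ with the following property. Let $\Lambda\subset V(\Z)$ be a lattice with $\lambda(\Lambda)\leq H^{4/5}$, let $F$ be an integral polynomial on $\Lambda$, and let $k\in\{1,2\}$. Let $\mathcal P$ be a set of primes in $(w,z]$. Suppose that for $p\in\mathcal P$ the polynomial $F$ vanishes on a proportion $k/p+O(p^{-2})$ of $\Lambda/p\Lambda$, with an absolute implied constant. Then, in any ball of radius at least $r/2$ in $\Lambda\otimes\R$, the proportion of lattice points at which $F$ has no prime factor in $\mathcal P$ is $\asymp\prod_{p\in\mathcal P}(1-1/p)^k$.
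\end{lemma}

\begin{proof}
For $d\le H^{1/30}$, the points of the ball are equidistributed modulo $d\Lambda$ with relative error $O(dH^{-1/10})$. The fundamental lemma of the sieve \cite[Lemma 6.3]{IK04}, with level $H^{1/30}$, shows that the proportion is $1+O(e^{-1/(30\kappa)})$ times the product of the local densities, with a further error $O(H^{-1/30})$.
\end{proof}

\begin{lemma}[{\cite[Lemma 2.1]{BHB21}}]\label{L:ekedahl}
Let $B_1,\dots,B_n,K,Z\geq2$, and put $U=B_1\cdots B_n$. Let $F_1,\dots,F_m\in\Z[t_1,\dots,t_n]$ have no common factor, degrees at most $d$, and coefficients of size at most $K$. The number of integer points with $|t_i|\leq B_i$ at which the $F_j$ have a common prime factor greater than $Z$ is
\[
\ll_{d,n}U\log(UK)\Bigl(\frac1{Z\log Z}+\frac1{\min B_i}\Bigr).
\]
\end{lemma}

\begin{lemma}[{\cite[Lemma 3.2]{GT12}}]\label{L:vino}
Let $0<\delta<1/2$ and $\varepsilon\leq\delta/2$. Suppose that $\alpha n$ lies in a given interval of length $\varepsilon$ in $\R/\Z$ for at least $\delta N$ integers $1\le n\leq N$. Then $\|q\alpha\|\ll\varepsilon\delta^{-O(1)}/N$ for some integer $1\leq q\ll\delta^{-O(1)}$.
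\end{lemma}

\subsection{Lattices attached to one or two points}
Let $\Pi_x$ be the projection of $\Z^5$ to the hyperplane orthogonal to $x$. It is dual to $x^\perp$, and $\det x^\perp=|x|$. For $x\in\XX$, all successive minima of $x^\perp$ equal $M$ up to powers of $\LL$, and those of $\Pi_x$ equal $1/M$ up to powers of $\LL$.

For $x'\neq\pm x$, let $g$ be the greatest common divisor of the $2\times2$ minors of $(x,x')$, and let $\vartheta$ be the angle between $x$ and $x'$. Put
\[
s=s(x,x')=g/\sin\vartheta,\qquad \Gamma_{x,x'}=\Lambda_x\cap\Lambda_{x'}^{(3)} .
\]
Part (ii) of the next lemma follows the argument of \cite[Lemma 2.1]{BZ26}.

\begin{lemma}\label{L:lat}
Let $x,x'\in\XX$ with $x'\neq\pm x$.
\begin{enumerate}[(i)]
\item All but $o(A^5)$ primitive vectors of length between $A$ and $2A$ belong to $\XX$.
\item $\lambda(\Lambda_x)\lesssim M$, $\lambda(\Lambda_x\cap\Lambda_{x'})\lesssim M^2$ and $\lambda(\Lambda_x^{(3)})\lesssim M^3$. The products of one form from $x^\perp$ and three forms from $x'^\perp$ span $\Gamma_{x,x'}\otimes\R$.
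\item $\det\Lambda_x\asymp A^4$, $\det(\Lambda_x\cap\Lambda_{x'})\asymp A^8/s$ and $\det\Gamma_{x',x}\asymp A^4s^{-3}\det\Lambda_x^{(3)}$.
\item For each $x\in\XX$, we have $\E_{x'\in\XX\setminus\{\pm x\}}\,s(x,x')^2\ll1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A vector that is left out is killed by a primitive linear form $\ell$ with $|\ell|\ll M\LL^{-1/3}$. Each such $\ell$ kills $O(A^4/|\ell|)$ vectors. The total is $O(A^5\LL^{-4/3})$.

(ii) The three lattices are spanned over $\R$ by monomials times, respectively, one basis vector of $x^\perp$; one basis vector from each of $x^\perp$ and $x'^\perp$; and three basis vectors of $x^\perp$. This and the last assertion can be checked on monomials, after taking $x$ and $x'$ to be coordinate vectors over $\R$.

(iii) In unimodular coordinates with $x=(1,0,0,0,0)$ and $x'=(a,g,0,0,0)$, evaluation at $x'$ maps $\Lambda_x$ onto $g\Z$ and $\Lambda_x^{(3)}$ onto $g^3\Z$. Its norms on these two spaces are $\asymp A^4\sin\vartheta$ and $\asymp A^4\sin^3\vartheta$, as one sees in orthonormal coordinates. Now use \eqref{E:ker}.

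(iv) The image of $x'$ in $\Pi_x$ is $gu$ with $u$ primitive, and $s\asymp A/|u|$. Each $u$ comes from $O(A/|u|)$ vectors $x'$. Hence
\[
\sum_{x'}s^2\ll A^3\sum_{u\in\Pi_x,\ 0<|u|\leq2A}|u|^{-3}\ll A^3\bigl(A^2+\LL^{O(1)}M^3\bigr)\ll A^5 .\qedhere
\]
\end{proof}

The map $f\mapsto(L,Q)$ identifies $\Lambda_x/\Lambda_x^{(3)}$ with $\Z^{14}$. So Lemma \ref{L:sieve}, applied with the primes in $(w,z]$ not dividing $q$, gives
\begin{equation}\label{E:Tq}
0\leq\sT_qW_x\leq\sT_q\rho_x\ll q/\varphi(q),\qquad\text{and in particular}\quad W_x^\sharp\ll\log y .
\end{equation}

\begin{lemma}\label{L:pair}
Let $x,x'\in\XX$ with $x'\neq\pm x$. For an odd prime $p\nmid g$, each of $D_x$ and $D_{x'}$ vanishes modulo $p$ on a proportion $\varrho_p$ of $\Lambda_x\cap\Lambda_{x'}$, and both vanish on a proportion $O(p^{-2})$. For fixed $R\ge1$,
\[
\sum_{f\in\Lambda_x\cap\Lambda_{x'},\ |f|\leq RH}(1+\rho_x(f))(1+\rho_{x'}(f))\ll H^{68}A^{-8}s^{3/2}.
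\]
\end{lemma}

\begin{proof}
Modulo $p$, take $x,x'$ to be the first two coordinate vectors. The pairs $(L,Q)$ at the two points are each uniformly distributed, and share only the coefficient $c$ of $X_0^2X_1^2$. For every value of $c$, the polynomial $D_x$ in the remaining coefficients is nonzero: take $L=X_1$ and $Q=cX_1^2+X_2X_3+X_4^2$. So, given $c$, the two discriminants vanish independently, each with probability at most $5/p$.

By Lemmas \ref{L:sieve} and \ref{L:lat}, the sum is $\ll H^{68}A^{-8}s\,(g/\varphi(g))^2$. Finally, $(g/\varphi(g))^2\ll s^{1/2}$.
\end{proof}

\section{Soluble conics in short progressions}\label{S:lower}

We prove Proposition \ref{P:A} by counting pairs consisting of a form and a rational point on its conic. Fix $x\in\XX$ and $f\in\Lambda_x$ with $G_x(f)>0$. Since $G_x\ll\log y$, it suffices to show that $W_x^\sharp(f)\gg\log y$. Put
\[
q=y!,\qquad B=H^2A^4 .
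\]

We regard $L$ and $Q$ as integral forms on $\Pi_x$. Let $\ell_0^*$ be the real linear form with $\ell_0^*(x)=1$ that vanishes on $\Pi_x$, so that $|\ell_0^*|\asymp1/A$. Using $\ell_0^*$ in place of $\ell_0$ in \eqref{E:jet} replaces $Q$ by a real form $Q^*\equiv Q\pmod L$. Since $\chi$ is admissible, the pair $(L/HA^3,\,Q^*/HA^2)$, in orthonormal coordinates, lies in a fixed compact set of pairs defining smooth conics with real points. As $\det\Pi_x\asymp1/A$, and by compactness at the primes $p\le w$, we have
\begin{equation}\label{E:sizes}
|L|\asymp HA^3,\qquad |D_x(f)|\asymp H^5A^{10},\qquad v_p(D_x(f))\ll1\quad(p\leq w).
\end{equation}
If $y$ is large, then \eqref{E:sizes} also holds for every $f'=f+qh$ with $h\in\Lambda_x$ and $|h|\leq r$. Moreover $D_x(f')$ has no prime factor in $(w,y]$.

For primitive $v\in\Pi_x$, let $v^\perp\subset x^\perp$ be its annihilator. Let $\Lambda_{x,v}\subset\Lambda_x$ be the lattice of forms whose conic at $x$ contains $v$. It is the kernel of a surjection $\Lambda_x\to\Z^2$, given by the values of $L$ and $Q$ at $v$.

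\begin{definition}
A primitive vector $v\in\Pi_x$ is \emph{suitable} if $B/2\leq|v|\leq B$ and
\[
L(v)\equiv Q(v)\equiv0\pmod q,\qquad \mathrm{dist}(f,\Lambda_{x,v}\otimes\R)\leq qr/2,\qquad \lambda(v^\perp)\leq H^{5/2}.
\]
\end{definition}

\begin{lemma}\label{L:suit}
There are $\gg AB^4(r/H)^2$ suitable vectors. For each of them, $\det\Lambda_{x,v}\asymp A^9B^3$ and $\lambda(\Lambda_{x,v})\lesssim H^{3/4}$.
\end{lemma}

\begin{proof}
Let $\varepsilon$ be a small constant multiple of $qr/H$. The distance condition holds if
\[
|L(v)|\leq\varepsilon HA^3B,\qquad |Q^*(v)|\leq\varepsilon HA^2B^2 .
\]
Within $B/2\le|v|\le B$, this region contains $\gg\varepsilon^{-2}$ disjoint balls of radius $\gg\varepsilon B$, centred on the cone over the real conic.

Let $p^k$ exactly divide $q$. If $p>w$, there are $p^{2k}(1-p^{-2})$ primitive solutions of $L\equiv Q\equiv0$ modulo $p^k$. If $p\leq w$, there are $\gg p^{2k}$, by local solubility, \eqref{E:sizes} and Hensel's lemma. So there are $\gg q^2$ permitted classes modulo $q$. We impose primitivity by M\"obius inversion; the vectors divisible by an integer greater than $H$ number only $O(AB^4H^{-3})$. This gives
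\[
\gg A\varepsilon^2B^4q^{-2}\gg AB^4(r/H)^2=AB^4H^{-1/5}
\]
vectors satisfying every condition except the last.

By \eqref{E:ker}, $\det v^\perp\asymp AB\lesssim H^7$. If the last condition fails, $v$ is therefore killed by a primitive $\ell\in x^\perp$ with $|\ell|\lesssim H^{9/4}$. Each such $\ell$ kills $O(AB^3/|\ell|)$ vectors of length at most $B$. The total is $\lesssim B^3H^{27/4}\ll AB^4H^{-1/4}$, which is negligible.

The determinant of $\Lambda_{x,v}$ follows from \eqref{E:ker}, the successive functionals having norms $\asymp A^4$, $A^3B$ and $A^2B^2$. For the last assertion, consider the chain
\[
\Lambda_x^{(3)}\ \subset\ \Lambda'=\Lambda_x^{(3)}+\ell_0^2\,v^\perp x^\perp\ \subset\ \Lambda_{x,v}=\Lambda'+\ell_0^3\,v^\perp .
\]
Let $n$ run through a reduced basis of $v^\perp$. Modulo $\Lambda_x^{(3)}\otimes\R$, the generator $\ell_0^2n\ell_i$ equals $(\ell_0^*)^2n\ell_i$, which has norm $\lesssim A^{-2}H^{5/2}M\lesssim H^{3/4}$. Since $\lambda(\Lambda_x^{(3)})\lesssim H^{3/4}$, it follows that $\lambda(\Lambda')\lesssim H^{3/4}$. Likewise, $\ell_0^3n$ equals $(\ell_0^*)^3n$ modulo $\Lambda'\otimes\R$, and this has norm $O(1)$.
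\end{proof}

\begin{proof}[Proof of Proposition \ref{P:A}]
Let $v$ be suitable. By the congruence condition, $(f+q\Lambda_x)\cap\Lambda_{x,v}$ is a coset of $q\Lambda_{x,v}$. By the distance condition, the region $|f'-f|\leq qr$ contains a ball of radius $qr/2$ in $\Lambda_{x,v}\otimes\R$. This ball contains $\asymp r^{67}A^{-9}B^{-3}$ points $f'$ of the coset. By \eqref{E:alpha}, $D_x$ vanishes modulo $p$ on a proportion $1/p+O(p^{-2})$ of $\Lambda_{x,v}$. So Lemma \ref{L:sieve}, with the primes in $(y,z]$, shows that $W_x(f')=\LL$ for a proportion $\gg(\log y)/\LL$ of these points.

We impose one more condition. In unimodular coordinates with $v=(1,0,0,0)$, the forms attached to $f'$ are
\[
L'=\sum_{i\geq2}a_i\ell_i,\qquad Q'=\ell_1\sum_{i\geq2}b_i\ell_i+Q''(\ell_2,\ell_3,\ell_4).
\]
We require the three minors $a_ib_j-a_jb_i$ to have no common prime factor $p>z$. This says that $L'\not\equiv0$ and that $v$ is a smooth point of the conic modulo every such $p$. Use a reduced basis of $\Lambda_{x,v}$ to give coordinates on the coset. The minors become polynomials with coefficients of size $H^{O(1)}$, whose only common factors are integers composed of primes at most $y$. By Lemma \ref{L:ekedahl}, the requirement removes a proportion $\lesssim z^{-1}+H^{-1/10}$. Summing over $v$, the number of remaining pairs $(v,f')$ is
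\begin{equation}\label{E:pairs}
\gg AB^4\frac{r^2}{H^2}\cdot\frac{r^{67}}{A^9B^3}\cdot\frac{\log y}{\LL}=\frac{r^{69}}{A^4}\cdot\frac{\log y}{\LL}.
\end{equation}

We claim that each $f'$ occurs in $O(1)$ pairs. The integer $D_x(f')$ is a bounded integer times $O(1)$ primes greater than $z$. The content of $L'$ divides $D_x(f')$ and has no prime factor greater than $z$, so it is bounded. Hence the rank three lattice $\Pi_x\cap\ker L'$ has determinant $\asymp HA^2$.

Let $p>z$, and let $p^k$ exactly divide $D_x(f')$. The conic has a smooth point modulo $p$, so over $\Z_p$ the form $Q'$ on this lattice is equivalent to $t_1t_2-up^kt_3^2$, with $u$ a unit. At a zero that is smooth modulo $p$, one of $t_1,t_2$ is a unit and the other is divisible by $p^k$. The vectors $v$ paired with $f'$ therefore lie in $O(1)$ lattices of rank three and determinant
\[
\gg HA^2\cdot H^5A^{10}=B^3 .
\]
In each of these, the vectors of length at most $B$ are either $O(1)$ in number or contained in a plane. A plane contains at most two projective zeros of a nondegenerate ternary form. This proves the claim.

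The average defining $W_x^\sharp(f)$ has $\asymp r^{69}A^{-4}$ terms. So \eqref{E:pairs} gives $W_x^\sharp(f)\gg\log y$.
\end{proof}

\section{Translations by forms with a triple point}\label{S:transl}

Fix $x\in\XX$, with short basis $\ell_1,\dots,\ell_4$ of $x^\perp$. All estimates in this section are uniform in $x$.

For each $x'\in\XX\setminus\{\pm x\}$, choose a basis $m_1,\dots,m_4$ of $x'^\perp$ with $|m_j|\leq\LL M$. This quadruple determines $\pm x'$. There are $\asymp M^{20}$ points $x'$, and $\lesssim M^{20}$ quadruples of integral linear forms of this size. So we may treat the $m_j$ as independent variables, at the cost of powers of $\LL$.

Let $\eta$ be a real linear functional on $\Gamma_{x,x'}\otimes\R$, and let $c$ be a product of two of the $m_j$. Define $b_j\in\Hom(x^\perp,\R)$ by $b_j(\ell)=\eta(cm_j\ell)$. For any indices $j,k,l$, the forms
\[
n=m_j(x)m_k-m_k(x)m_j,\qquad n'=m_j(x)m_l-m_l(x)m_j
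\]
vanish at both $x$ and $x'$. Computing $\eta(cnn')$ in two ways gives
\begin{equation}\label{E:star}
\bigl(m_j(x)b_l-m_l(x)b_j\bigr)(n)=\bigl(m_j(x)b_k-m_k(x)b_j\bigr)(n').
\end{equation}
The next two lemmas both rest on this identity.

\begin{lemma}\label{L:fine}
For all but $o(A^5)$ points $x'\in\XX$, we have $\lambda(\Gamma_{x,x'})\leq H^{0.99}$.
\end{lemma}

\begin{proof}
If the bound fails, there is a nonzero functional $\eta$, integral on $\Gamma_{x,x'}$, with $|\eta|\ll H^{-0.99}$. By Lemma \ref{L:lat}(ii), we can choose $c$ so that some $b_l$ is nonzero. The sixteen integers $b_j(\ell_i)$ are $\lesssim H^{0.01}$, so there are $\lesssim H^{0.16}$ possibilities for them.

Fix them, and take $j,k,l$ distinct. Then \eqref{E:star} is a polynomial equation of bounded degree in $(m_1,\dots,m_4)$. It is nontrivial, since for $m_j(x)=1$, $m_l=0$ and $m_k\in x^\perp$ it reads $b_l(m_k)=0$. So it has $\lesssim M^{19}$ solutions of the given size. The total is $\lesssim H^{0.16}M^{19}$, which is $o(M^{20})$.
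\end{proof}

Call a character $\xi\in\Hom(\Lambda_x,\R/\Z)$ \emph{slow} on a sublattice if it agrees there, modulo $1$, with a real linear functional of norm $\lesssim1/H$.

\begin{lemma}\label{L:inverse}
Suppose that $\xi$ is slow on $\Gamma_{x,x'}$ for $\gtrsim A^5$ points $x'\in\XX$. Then $\xi=a+\theta$, where $a$ has finite order $\lesssim1$ and $\theta$ is slow on $\Lambda_x$.
\end{lemma}

\begin{proof}
We are given $\gtrsim M^{20}$ quadruples. Hence there are $\gtrsim M^{10}$ pairs $(m_1,m_2)$ with $m_1(x)\neq0$ that have $\gtrsim M^{10}$ completions each. Fix such a pair, and put $c=m_1m_2$.

\emph{Step 1: there is $1\leq q\lesssim1$ such that $\|q\,\xi(cX_j\ell_i)\|\lesssim1/M$ for all $i,j$.}
Consider the lattice of rank nine
\[
\Delta=\{(m,b)\in\Z^5\times\Hom(x^\perp,\R):\ b(\ell)\equiv\xi(cm\ell)\bmod1\ \text{ for all }\ell\in x^\perp\},
\]
where $m$ is viewed as a linear form. Give it the norm $|m|/M+\max_i|b(\ell_i)|$. Let $g_1,\dots,g_9$ be a reduced basis, with norms $\lambda_1,\dots,\lambda_9$. Then all $\lambda_i\ll1$, and $\prod\lambda_i\asymp M^{-5}$.

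Each completion, with its functional $\eta$, gives points $(m_j,b_j)\in\Delta$ of norm $\lesssim1$, because $M^4/H\lesssim1$. Given $m_j$, there are $\lesssim1$ possibilities for $b_j$. So for $\gtrsim M^5$ values of $m_3$, there are $\gtrsim M^5$ values of $m_4$ that share the same $b_1$ and $b_3$.

Fix such an $m_3$. Equation \eqref{E:star} with $(j,k,l)=(1,3,4)$ shows that the corresponding points $(m_4,b_4)$ are all zeros of one real functional
\[
\Phi(m,b)=b(n)-t(m),\qquad n=m_1(x)m_3-m_3(x)m_1,
\]
where $t$ is linear. If $\Phi(g_i)\neq0$, then $\Phi$ has $\lesssim\prod_{j\neq i}\lambda_j^{-1}\asymp\lambda_iM^5$ zeros of norm $\lesssim1$ in $\Delta$. Hence there is a constant $C_1$, independent of $m_3$, such that $\Phi(g_i)=0$ whenever $\lambda_i<\LL^{-C_1}$. So $\Phi$ is a real combination of the dual basis vectors $g_i^*$ with $\lambda_i\geq\LL^{-C_1}$.

Each of these dual vectors is integral on $\Delta$ and has norm $\lesssim1$. It therefore has the form $(m,b)\mapsto b(k_i)-t_i(m)$, where $k_i\in x^\perp$ has coordinates $\lesssim1$ in the basis $\ell_1,\dots,\ell_4$, and
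\[
\xi(cmk_i)\equiv t_i(m)\bmod 1,\qquad |t_i|\lesssim1/M .
\]
The form $n$ lies in the real span of these $k_i$. The linear map $m_3\mapsto n$ is onto $x^\perp\otimes\R$, and a proper subspace contains only $\lesssim M^4$ of our values of $m_3$. Hence the $k_i$ span $x^\perp\otimes\R$. Step 1 now follows from Cramer's rule.

\emph{Step 2: varying $m_1$ and $m_2$.}
By the pigeonhole principle, one value of $q$ serves for $\gtrsim M^{10}$ pairs. The expression $q\,\xi(m_1m_2X_j\ell_i)$ is bilinear in $(m_1,m_2)$. For $\gtrsim M^5$ values of $m_1$, there is in each coordinate direction a line containing $\gtrsim M$ permitted values of $m_2$. Apply Lemma \ref{L:vino} on these lines. Then fix the resulting multiplier by the pigeonhole principle, and repeat the argument for $m_1$. We obtain a new integer $1\le q\lesssim1$ such that
\[
\|q\,\xi(h\ell_i)\|\lesssim M^{-3}\qquad\text{for all $i$ and all cubic monomials }h .
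\]

\emph{Step 3: lifting to a real functional.}
The small real representatives of these values define a real functional $\theta_0$ on $x^\perp\otimes\Z[X_0,\dots,X_4]_3$. Multiplication maps this module onto $\Lambda_x$. The $\ell_i$ are part of a unimodular system of coordinates, so the kernel is generated by the elements $\ell_i\otimes\ell_jh-\ell_j\otimes\ell_ih$, with $h$ a quadratic monomial. On each of these, $\theta_0$ takes an integer value of size $\lesssim M^{-2}$, which must be zero.

Thus $\theta_0$ descends to $\Lambda_x$, where it agrees with $q\xi$ modulo $1$. Every $f\in\Lambda_x\otimes\R$ can be written as $\sum\ell_ih_i$ with $|h_i|\lesssim|f|/M$. Therefore $|\theta_0|\lesssim M^{-4}\le1/H$, and we take $\theta=\theta_0/q$.
\end{proof}

\begin{lemma}\label{L:beta}
There are absolute constants $\beta_q>0$, with $\sum_q\beta_qq^{1/10}<\infty$, such that a character $a$ of $\Lambda_x$ of order $q\lesssim1$ vanishes on $\Gamma_{x,x'}$ for a proportion $O(\beta_q)$ of the points $x'\in\XX$.
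\end{lemma}

\begin{proof}
Let $p^k$ exactly divide $q$, and let $a_p\colon\Lambda_x\to\Z/p^k\Z$ be the $p$-part of $a$. For some $i$, the symmetric trilinear form $\tau(m,m',m'')=a_p(mm'm''\ell_i)$ is nonzero modulo $p$. If $a$ vanishes on $\Gamma_{x,x'}$, then $\tau$ vanishes on $x'^\perp$. We bound the probability of this event, for $x'$ uniformly distributed among primitive vectors modulo $p^k$, in two ways.

For $p>3$, the nonzero cubic form $\tau(m,m,m)$ modulo $p$ has at most three linear factors. So the probability is $O(p^{-4})$. This is trivially true for $p\le3$ as well.

For three independent uniform arguments, $\tau$ vanishes with probability at most $3p^{-k/3}$. Indeed, substituting the arguments one at a time, some substitution must raise the valuation of the content by at least $k/3$. A random triple in a random $x'^\perp$, independent modulo $p$, is uniform among all triples that are independent modulo $p$. These make up more than half of all triples. So the probability is also $O(p^{-k/3})$.

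Define $\beta_q$ multiplicatively, with $\beta_{p^k}$ a large constant times $\min(p^{-4},p^{-k/3})$. Then $\sum_{k\geq1}\beta_{p^k}p^{k/10}\ll p^{-2}$. Each residue class modulo $q$ contains a proportion $O(q^{-5})$ of $\XX$, and the lemma follows.
\end{proof}

Suppose that $\lambda(\Gamma_{x,x'})\leq H^{0.99}$, and choose a reduced basis $(\gamma_i)$ of $\Gamma_{x,x'}$. Let $\sP_{x,x'}$ be the operator that averages a function over its translates by the vectors $\sum n_i\gamma_i$, with integers $|n_i|\leq H\LL^{-3}/|\gamma_i|$. For all other $x'$, put $\sP_{x,x'}=0$. Write
\[
U_x=W_x-W_x^\sharp .
\]

\begin{proposition}\label{P:smooth}
For fixed $R\ge1$,
\[
\E_{x'\in\XX}\sum_{f\in\Lambda_x,\ |f|\leq RH}|\sP_{x,x'}U_x(f)|^2\ll\bigl(y^{-1/20}+o(1)\bigr)H^{69}A^{-4}.
\]
\end{proposition}

\begin{proof}
Let $u$ be $W_x$ restricted to $|f|\leq2RH$, and put $N_0=H^{69}A^{-4}$. A hat on an operator denotes its Fourier multiplier. By Plancherel's formula on $\Lambda_x$, the left side is at most
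\begin{equation}\label{E:planch}
\int|\hat u(\xi)|^2\,|1-\hat\sT_{y!}(\xi)|^2\,b(\xi)\,d\xi,\qquad b(\xi)=\E_{x'}|\hat\sP_{x,x'}(\xi)|^2 .
\end{equation}
If $|\hat\sP_{x,x'}(\xi)|\geq\LL^{-2}$, then $\|\xi(\gamma_i)\|\ll\LL^5|\gamma_i|/H$ for all $i$, so $\xi$ is slow on $\Gamma_{x,x'}$. By Lemma \ref{L:inverse}, there is a constant $C_2$ such that $b(\xi)\ll\LL^{-3}$ outside the sets
\[
\mathfrak M_q=\{a+\theta:\ a\text{ has order }q,\ |\theta|\leq\LL^{C_2}/H\},\qquad q\leq\LL^{C_2}.
\]

Suppose that $\xi=a+\theta\in\mathfrak M_q$ and $|\hat\sP_{x,x'}(\xi)|\geq\LL^{-2}$. Then $\|a(\gamma_i)\|\lesssim H^{-0.01}$ for all $i$, so $a$ vanishes on $\Gamma_{x,x'}$. By Lemma \ref{L:beta}, we have $b(\xi)\ll\LL^{-3}+\beta_q$ on $\mathfrak M_q$.

On $\mathfrak M_q$ we also have $\hat\sT_q=1+o(1)$. So \eqref{E:Tq} gives
\[
\int_{\mathfrak M_q}|\hat u|^2\ll\sum_f|\sT_qu(f)|^2\ll(q/\varphi(q))^2N_0\ll q^{1/20}N_0 .
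\]
If $q\leq y$, then $1-\hat\sT_{y!}=o(1)$ on $\mathfrak M_q$. Finally, $\int|\hat u|^2\ll\LL^2N_0$. Hence \eqref{E:planch} is
\[
\ll N_0\Bigl(o(1)+\sum_{q>y}\beta_qq^{1/20}\Bigr)\ll N_0\bigl(o(1)+y^{-1/20}\bigr).\qedhere
\]
\end{proof}

\section{The second moments}\label{S:second}

\begin{proof}[Proof of Proposition \ref{P:B}]
Choose a Lipschitz function $\omega$ on $V(\R)$ with $\one_{|f|\leq R}\leq\omega\leq\one_{|f|\leq2R}$. It suffices to bound $\E_{x,x'\in\XX}J(x,x')$, where
\[
J(x,x')=H^{-68}A^8\sum_{f\in\Lambda_x\cap\Lambda_{x'}}\omega(f/H)\,U_x(f)U_{x'}(f).
\]
Since $|U_x|\leq\LL$, the pairs with $x'=\pm x$ contribute $O(\LL^2H/A)=o(1)$.

Put $Y=y^{1/100}$. Call any other pair \emph{good} if $s\leq Y$ and both $\lambda(\Gamma_{x,x'})$ and $\lambda(\Gamma_{x',x})$ are at most $H^{0.99}$. By Lemmas \ref{L:lat}(iv) and \ref{L:fine}, the proportion of pairs that are not good is $O(Y^{-2})+o(1)$. By \eqref{E:Tq} and Lemma \ref{L:pair}, we have $J\ll(\log y)^2s^{3/2}$ whenever $x'\ne\pm x$. H\"older's inequality and Lemma \ref{L:lat}(iv) show that the pairs that are not good contribute
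\[
\ll(\log y)^2Y^{-1/2}+o(1).
\]

Now let $(x,x')$ be good. For $\gamma\in\Gamma_{x,x'}$ and $\gamma'\in\Gamma_{x',x}$, we have
\[
U_x(f+\gamma+\gamma')=U_x(f+\gamma),\qquad U_{x'}(f+\gamma+\gamma')=U_{x'}(f+\gamma').
\]
Replace $f$ by $f+\gamma+\gamma'$ in $J$, and average over the translations that define $\sP_{x,x'}$ and $\sP_{x',x}$. These change $\omega(f/H)$ by $O(\LL^{-3})$. Hence
\[
J(x,x')=H^{-68}A^8\sum_{f\in\Lambda_x\cap\Lambda_{x'}}\omega(f/H)\,\sP_{x,x'}U_x(f)\,\sP_{x',x}U_{x'}(f)+O(Y/\LL).
\]
By the inequality $2|ab|\leq a^2+b^2$ and symmetry, it is enough to bound the corresponding sum of $F=|\sP_{x,x'}U_x|^2$.

The function $F$ is constant on cosets of $\Lambda_x^{(3)}$, a lattice of rank $55$. A coset that meets the ball $|f|\leq2RH$ has $\gg H^{55}/\det\Lambda_x^{(3)}$ points in the ball $|f|\leq3RH$. It has $\ll H^{54}/\det\Gamma_{x',x}$ points there that also lie in $\Lambda_{x'}$. So Lemma \ref{L:lat}(iii) gives
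\[
\sum_{f\in\Lambda_x\cap\Lambda_{x'},\ |f|\leq2RH}F(f)\ll\frac{Y^3}{HA^4}\sum_{f\in\Lambda_x,\ |f|\leq3RH}F(f).
\]
By Proposition \ref{P:smooth}, the good pairs contribute $O(Y^3y^{-1/20})+o(1)$. Both contributions are $O(y^{-1/300})+o(1)$.
\end{proof}

The last estimate is a weighted form of the variance computation in \cite{BLS23}.

\begin{proof}[Proof of Proposition \ref{P:C}]
Put $\chi_p(x,f)=\one_{p\nmid D_x(f)}/(1-\varrho_p)$ for $w<p\leq y$, and $\chi_p=1$ for $p>y$. Define
\begin{align*}
I_S(x,x')&=\int_\Omega\psi(f)\chi(x,f)\chi(x',f)\,\delta(f(x))\,\delta(f(x'))\,df,\\
I_p(x,x')&=\int_{V(\Z_p)}\chi_p(x,f)\chi_p(x',f)\,\delta(f(x))\,\delta(f(x'))\,df .
\end{align*}
At any prime $p$, the measure $\delta(f(x))\delta(f(x'))\,df$ has total mass $p^{v_p(g)}$.

Expand $H^{-70}\sum_f\psi(\tilde f)N[G](f)^2$ as an average over $(x,x')$. The pairs with $x'=\pm x$ contribute $O_y(H/A)=o(1)$. For the other pairs we have $\lambda(\Lambda_x\cap\Lambda_{x'})\lesssim H^{1/2}$. Counting lattice points in residue classes therefore gives, uniformly in $x$ and $x'$,
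\[
H^{-68}A^8\sum_{f\in\Lambda_x\cap\Lambda_{x'}}\psi(\tilde f)G_x(f)G_{x'}(f)=I_S(\tilde x,\tilde x')\prod_{p>w}I_p(x,x')+o(s).
\]

The main term is a function of the adelic pair $(x,x')$, and it is $O_y(s)$. For any $Y>y$, we can make it continuous by omitting the primes $p>Y$ and inserting a cutoff near the locus where $x$ and $x'$ are proportional at one of the remaining places. This changes it only where $s>Y$. By Lemma \ref{L:lat}(iv), its average over $\XX^2$ changes by $O_y(1/Y)$. The same is true of its adelic integral: $s^2$ is integrable, since $v_p(g)\geq j$ has probability $O(p^{-4j})$ and $\sin\vartheta\leq t$ has probability $O(t^4)$. By Lemma \ref{L:lat}(i), $\XX$ equidistributes. So the second moment tends to
\[
\iint I_S\cdot\prod_{p>w}\iint I_p .
\]

Fubini's theorem gives $\iint I_S=\int\psi\sigma^2$. If $p\nmid g$, the computation modulo $p$ in Lemma \ref{L:pair} gives $I_p=1+O(p^{-2})$. In general $I_p=O(p^{v_p(g)})$. Hence $\iint I_p=1+O(p^{-2})$, and these constants are absolute. The second moment therefore tends to $(1+O(1/w))\int\psi\sigma^2$, with an absolute constant.

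The same count for the single lattices $\Lambda_x$ shows that $H^{-70}\sum_f\psi(\tilde f)\sigma(\tilde f)N[G](f)$ tends to $\int\psi\sigma^2$; here every factor with $p>w$ is exactly $1$. The sum $H^{-70}\sum_f\psi(\tilde f)\sigma(\tilde f)^2$ has the same limit. Expanding the square proves the proposition.
\end{proof}

\section{The local-global principle and the proof of Theorem \ref{T:main}}\label{S:final}

\begin{proof}[Proof of Theorem \ref{T:LG}]
Let $\mathcal A$ be the set of $f\in V(\Z)$ with a simple inflectional tangent over $\Q$. Let $\mathcal B\supset\mathcal A$ be the set of $f$ with an inflectional tangent over every $\Q_\nu$. The zeros of $\Theta$ have density zero. So, by Lemma \ref{L:geom}(ii), the upper density of $\mathcal B$ is at most $\prod_{\nu\in S}\mu_\nu$. By Theorem \ref{T:S}, the lower density of $\mathcal A$ is at least $(1-C/w)\prod_{\nu\in S}\mu_\nu$.

Letting $w\to\infty$, we find that $\mathcal A$ and $\mathcal B$ both have density $\prod_\nu\mu_\nu$. This is positive by Proposition \ref{P:local}. The set of forms with an inflectional tangent over $\Q$ lies between $\mathcal A$ and $\mathcal B$.
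\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $f\in\mathcal A$ with $\Theta(f)\neq0$. By Lemma \ref{L:geom}(i), $X_f$ is smooth and contains a curve of degree at most $8$ that is birational to $\PP^1$ over $\Q$. These forms have density $\prod_\nu\mu_\nu>0$, which proves (i).

They make up 100\% of $\mathcal B$. The forms with an inflectional tangent over $\R$ have density $\mu_\infty$, so our forms make up a proportion $\prod_p\mu_p$ of those. This exceeds $0.84$ by Proposition \ref{P:local}, which proves (ii).
\end{proof}

\end{document}
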